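\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{ex}{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sph}{\mathbb S}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title{Energy quantization without conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study maps from an $n$-dimensional domain into a closed manifold which are approximately critical for an energy $\int W(x,u,\na u)$. The integrand is only assumed to be of class $C^1$, and strictly convex and $n$-homogeneous in the gradient. For continuous stationary maps we prove the removability of isolated singularities, the energy identity and the no-neck property, for every $n\ge2$ and every target. Thus these conclusions need only invariance under dilations. Above the critical dimension the analogous statement is false: in dimension three the energy identity fails for smooth critical points of quadratic energies arbitrarily close to the Dirichlet energy.
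\end{abstract}

\maketitle

\section{Introduction}

Variational problems which are invariant under dilations are typically noncompact, because a solution can shrink to a point while keeping its energy. For harmonic maps from surfaces this is all that can happen. Along a sequence of bounded energy finitely many harmonic spheres split off \cite{SU}, they account for all of the lost energy, and their images are joined without necks \cite{Jost,Parker,DT,QT}. The energy identity has been extended to general conformally invariant quadratic functionals on surfaces \cite{LaR} and to $n$-harmonic maps in dimension $n$ \cite{WW}. For regular $n$-harmonic maps the no-neck property is also known, see Cheung--Hong \cite{CH} and the recent work of Di Matteo--Lamm \cite{DL}. For minimizing sequences we refer to \cite{DK}.

All these results concern conformally invariant energies. Many energies of continuum physics are invariant under dilations without being conformally invariant, for instance those of liquid crystals with unequal elastic constants \cite{HKL,CL}. Their Euler--Lagrange systems are coupled in the highest order terms, and there is no Hopf differential. This raises the question whether energy quantization is a consequence of conformal invariance or merely of scaling. We answer it for strictly convex integrands. In the critical dimension scaling suffices. Above it, the quantization known for harmonic maps can be destroyed by an arbitrarily small anisotropy.

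Let $n\ge2$ and $n'=n/(n-1)$, let $\Omega\subset\R^n$ be a bounded domain, and let $N\subset\R^K$ be a smooth closed submanifold with nearest point projection $\pi$. We consider
\[
 E(u)=\int W(x,u,\na u)\dd x,
\]
where $W(x,p,P)$ is a $C^1$ function of $x\in\R^n$, $p\in N$ and $P\in\operatorname{Hom}(\R^n,T_pN)$ such that
\begin{equation}\label{W}
 W(x,p,\cdot)\text{ is strictly convex},\qquad W(x,p,tP)=t^nW(x,p,P)\quad\text{for }t\ge0.
\end{equation}
No symmetry and no modulus of convexity is required.

\begin{ex}
The $n$-energy of any smooth Riemannian metric satisfies \eqref{W}. So do $\sum_\alpha|\p_\alpha u|^n$ and the energy density $\int_{\sph^{n-1}}F(u,\na u\,\xi)^n\dd\xi$ of a map into a Finsler manifold $(N,F)$. For $n=2$ every positive definite quadratic form in $\na u$ with $C^1$ coefficients is allowed. This includes the Oseen--Frank density of a planar field $u\colon\Omega\to\sph^2$,
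\[
 K_1(\diverg u)^2+K_2(u\cdot\curl u)^2+K_3|u\times\curl u|^2+\min_iK_i\,\big(\tr(\na u)^2-(\diverg u)^2\big),
\]
with arbitrary $K_1,K_2,K_3>0$.
\end{ex}

We call a map $u\in C^0\cap W^{1,n}(\Omega,N)$ \emph{stationary with error} $f\in L^{n'}(\Omega,\R^K)$ if
\begin{align}
 \frac{\mathrm d}{\mathrm dt}\Big|_{t=0}E\big(\pi(u+t\varphi)\big)&=\int f\cdot\varphi\dd x
   &&\text{for all }\varphi\in C_c^\infty(\Omega,\R^K),\label{outer}\\
 \frac{\mathrm d}{\mathrm dt}\Big|_{t=0}E\big(u\circ(\mathrm{id}+tX)\big)&=\int f\cdot(\na u\,X)\dd x
   &&\text{for all }X\in C_c^\infty(\Omega,\R^n).\label{inner}
\end{align}
For $u\in C^2$ the second condition follows from the first on taking $\varphi=\na u\,X$. Continuity is part of the definition, but no uniform modulus of continuity is assumed. We do not discuss the regularity of arbitrary weak solutions.

In Section 2 we obtain H\"older estimates for solutions of small energy. In Section 3 we derive a Pohozaev identity from the energy-momentum tensor, which is traceless although it need not be symmetric. We then combine it with convexity to prove a Liouville theorem on $\R^n\setminus\{0\}$. This is the main step. It yields power decay along necks in Section 4, and with it the following extension of the theorems of Sacks--Uhlenbeck \cite{SU} and, for $n$-harmonic maps, Duzaar--Fuchs \cite{DF}.

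\begin{thm}\label{removable}
\textnormal{\textbf{(Removable singularities.)}}
Assume \eqref{W}. Let $x_0\in\Omega$, and let $u$ be stationary on $\Omega\setminus\{x_0\}$ with finite energy and error $f\in L^{n'}$. Then $u$ extends to a locally H\"older continuous map which satisfies \eqref{outer} on $\Omega$.
\end{thm}

For $x_0\in\Omega$ let $E_{x_0}(\omega)=\int_{\R^n}W(x_0,\omega,\na\omega)\dd y$. A \emph{bubble at} $x_0$ is a nonconstant continuous map $\omega\colon\R^n\to N$ of finite energy which is stationary for $E_{x_0}$ with zero error and has a limit $\omega(\infty)$ at infinity. Our main result, proved in Section 5, is the following.

\begin{thm}\label{main}
\textnormal{\textbf{(Energy identity and no-neck property.)}}
Assume \eqref{W}. Let $u_k\colon\Omega\to N$ be stationary with errors $f_k$, and suppose that
\[
 \int_\Omega|\na u_k|^n+|f_k|^{n'}\dd x\le\Lambda<\infty.
\]
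Then a subsequence converges weakly in $W^{1,n}$ to a continuous map $u$, which satisfies \eqref{outer} with $f$ the weak limit of $f_k$. Moreover, there are finitely many (possibly no) bubbles $\omega^i$ at points $x^i\in\Omega$, centers $x_k^i\to x^i$ and scales $r_k^i\to0$, such that
\begin{equation}\label{decomposition}
 u_k-u-\sum_i\left(\omega^i\Big(\frac{\cdot-x_k^i}{r_k^i}\Big)-\omega^i(\infty)\right)\longrightarrow0
 \quad\text{in }W^{1,n}_{loc}(\Omega)\text{ and in }L^\infty_{loc}(\Omega),
\end{equation}
and, as Radon measures on $\Omega$,
\begin{equation}\label{identity}
 W(x,u_k,\na u_k)\dd x\rightharpoonup W(x,u,\na u)\dd x+\sum_iE_{x^i}(\omega^i)\,\delta_{x^i}.
\end{equation}
\end{thm}

Since $W$ may depend on $x$, the theorem applies in charts to maps from a closed manifold. Exact homogeneity matters: the energy identity can fail for $\alpha$-harmonic maps as $\alpha\to1$ \cite{LW}.

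Now consider the Dirichlet energy in dimension $m\ge3$. By Lin \cite{Lin}, the energy lost along a sequence of stationary harmonic maps is carried by an $(m-2)$-rectifiable set. Its density is almost everywhere a finite sum of energies of harmonic two-spheres. This was shown by Lin--Rivi\`ere \cite{LR} for round spheres as targets and by Naber--Valtorta \cite{NV} in general. In view of Theorem \ref{main} one might expect the same for all positive definite quadratic integrands. In Section 6 we show that this is false.

\begin{thm}\label{failure}
\textnormal{\textbf{(Failure in dimension three.)}}
Let $0<\vep\le\frac1{20}$. For $u=(v,w)\colon\R^3\to\sph^2\times\sph^2$ set
\[
 W_\vep(u,\na u)=\tfrac12|\na u|^2-\vep\,(\p_1v^1+\p_2v^2)(w^1\p_3w^2-w^2\p_3w^1).
\]
There are smooth critical points $u_k$ of $\int W_\vep$, converging weakly in $W^{1,2}_{loc}$ to a constant, such that
\[
 W_\vep(u_k,\na u_k)\dd x\rightharpoonup\Theta\,\mathcal H^1|_\ell,\qquad
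 \tfrac12|\na u_k|^2\dd x\rightharpoonup\Theta'\,\mathcal H^1|_\ell,\qquad \Theta,\Theta'\notin4\pi\Z,
\]
where $\ell$ is the $x_3$-axis. On the other hand, for a smooth critical point independent of $x_3$, the energy per unit length is either infinite or a multiple of $4\pi$.
\end{thm}

\section{Small energy estimates and the energy gap}

In this section we use only \eqref{outer}. Let $\Pi_p$ be the orthogonal projection onto $T_pN$. We extend $W$ to all $P\in\R^{K\times n}$ as $W(x,p,\Pi_pP)+|P-\Pi_pP|^n$, which preserves \eqref{W}, and write $a=\p W/\p P$. By homogeneity and compactness, for $x\in\overline\Omega$ and $p\in N$,
\begin{equation}\label{bounds}
 a\cdot P=nW\ge c|P|^n,\qquad |a|\le C|P|^{n-1},\qquad |W_x|+|W_p|\le C|P|^n.
\end{equation}
Constants may depend on $W$, $N$ and $\Omega$ throughout. For each $\delta>0$ there is also a $C_\delta$ with
\begin{equation}\label{monotone}
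 |P-Q|^n\le\delta\big(|P|^n+|Q|^n\big)+C_\delta\big(a(x,p,P)-a(x,p,Q)\big)\cdot(P-Q).
\end{equation}
Indeed, the last product is nonnegative, and by strict convexity it has a positive minimum on the compact set where $|P|^n+|Q|^n=1$ and $|P-Q|^n\ge\delta$.

The left hand side of \eqref{outer} equals $\int a\cdot\na(\Pi_u\varphi)+W_p\cdot\Pi_u\varphi$. Since $a(x,u,\na u)$ has tangential columns, \eqref{outer} reads
\begin{equation}\label{EL}
 -\diverg a(x,u,\na u)=b(x,u,\na u)+f,
\end{equation}
where $b$ is continuous and $|b(x,p,P)|\le C|P|^n$. By mollification, \eqref{EL} can be tested with any compactly supported function in $C^0\cap W^{1,n}$.

If $u$ is stationary with error $f$, then $u(x_0+ry)$ is stationary for the integrand $W(x_0+ry,p,P)$, with error
\begin{equation}\label{scaling}
 \tilde f(y)=r^nf(x_0+ry),\qquad \|\tilde f\|_{L^{n'}}=r\|f\|_{L^{n'}}.
\end{equation}

The following estimate combines Widman's hole filling with a standard point selection argument.

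\begin{thm}\label{small}
\textnormal{\textbf{(Small energy estimate.)}}
There are $\vep_0,\alpha\in(0,1)$ and $C$ such that, if $u\in C^0\cap W^{1,n}$ satisfies \eqref{outer} on a ball $B_r\subset\Omega$ and
\[
 \mathcal E:=\int_{B_r}|\na u|^n+r^{n'}|f|^{n'}\dd x\le\vep_0,
\]
then $|u(x)-u(y)|\le C\mathcal E^{1/n}(|x-y|/r)^\alpha$ for $x,y\in B_{r/2}$.
\end{thm}

\begin{proof}
By \eqref{scaling} we may work on the unit ball centered at the origin. Suppose first that $\osc_{B_1}u\le\delta_0$, where $\delta_0$ is a small constant. Given $B_\rho(x)\subset B_1$, let $D(\rho)=\int_{B_\rho(x)}|\na u|^n$, and let $\bar u$ be the mean of $u$ over $B_\rho(x)\setminus B_{\rho/2}(x)$. Take a cutoff function $\eta$ supported in $B_\rho(x)$, equal to $1$ on $B_{\rho/2}(x)$, with $|\na\eta|\le4/\rho$. Testing \eqref{EL} with $\eta(u-\bar u)$ and using \eqref{bounds} and the Poincar\'e inequality, we get
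\[
 c\int\eta|\na u|^n\le C\big(D(\rho)-D(\rho/2)\big)+C\delta_0\int\eta|\na u|^n+C\rho\|f\|_{L^{n'}}D(\rho)^{1/n}.
\]
Fix $\delta_0$ so that the second term can be absorbed. By Young's inequality,
\[
 D(\rho/2)\le\vartheta D(\rho)+C\rho^{n'}\mathcal E
\]
with a constant $\vartheta<1$. Iteration gives $D(\rho)\le C\rho^{n\alpha}\mathcal E$ for $x\in B_{3/4}$ and $\rho\le1/4$, and the claim follows from Morrey's Dirichlet growth theorem.

Next we remove the assumption on the oscillation. By passing to slightly smaller balls we may assume that $u$ is uniformly continuous. Let $d(x)=1-|x|$, and let $\rho(x)$ be the largest $\rho\le d(x)$ with $\osc_{B_\rho(x)}u\le\delta_0$. Then $\gamma=\inf\rho/d$ is positive.

Suppose that $\gamma<1/2$, and choose $x$ with $\rho(x)<\min\{2\gamma,1/2\}\,d(x)$. For $y\in B_{\rho(x)}(x)$ we have $\rho(y)\ge\gamma d(x)/2>\rho(x)/4$. By the first part, the oscillation of $u$ on $B_{\rho(x)/8}(y)$ is at most $C\vep_0^{1/n}$. A chain of boundedly many such balls gives
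\[
 \delta_0=\osc_{B_{\rho(x)}(x)}u\le C\vep_0^{1/n},
\]
which is false for small $\vep_0$. Hence $\gamma\ge1/2$, and the first part applies on $B_{1/4}(x)$ for every $x\in B_{1/2}$.
\end{proof}

\begin{remark}
Applying the theorem to the frozen integrand and letting $r\to\infty$, we obtain an energy gap: every bubble satisfies $\int|\na\omega|^n>\vep_0$.
\end{remark}

Uniform convergence improves to strong convergence by the usual monotonicity argument.

\begin{lemma}\label{strong}
Let $U\subset\R^n$ be open, and let $y_k\colon U\to\overline\Omega$, $p_k\colon U\to N$ and $v_k\colon U\to\R^K$ be continuous and converge locally uniformly. Suppose that $v_k$ is bounded in $W^{1,n}_{loc}$ and that $\diverg a(y_k,p_k,\na v_k)$ is bounded in $L^1_{loc}$. Then $v_k$ converges strongly in $W^{1,n}_{loc}$.
\end{lemma}

\begin{proof}
Let $v=\lim v_k$ and $0\le\eta\in C_c^\infty(U)$. Testing with $\eta(v_k-v)$ shows that
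\[
 \int\eta\,a(y_k,p_k,\na v_k)\cdot\na(v_k-v)\to0.
\]
The same holds with $a(y_k,p_k,\na v)$ in place of $a(y_k,p_k,\na v_k)$, because the former converges strongly in $L^{n'}_{loc}$. Subtract, apply \eqref{monotone}, and let $\delta\to0$.
\end{proof}

\section{Energy-momentum tensor and a Liouville theorem}

In this section we bring in the variations of the domain. Let $a^\beta$ be the $\beta$-th column of $a$. The energy-momentum tensor is
\[
 T_{\alpha\beta}=W\delta_{\alpha\beta}-\p_\alpha u\cdot a^\beta .
\]
It is traceless by \eqref{bounds}. A change of variables turns \eqref{inner} into
\begin{equation}\label{conservation}
 \int T_{\alpha\beta}\,\p_\beta X^\alpha\dd x=-\int W_x\cdot X+f\cdot(\na u\,X)\dd x .
\end{equation}
Once a center $x_0$ is fixed, we write $\nu=(x-x_0)/|x-x_0|$, $B_t=B_t(x_0)$ and $A_t=B_{2t}\setminus B_t$. Thus $T(\nu,\nu)=W-(a\nu)\cdot\p_\nu u$.

\begin{prop}\label{Pohozaev}
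\textnormal{\textbf{(Pohozaev identity.)}}
Let $B_R\subset\Omega$, and let $u$ be stationary on $B_R\setminus\{x_0\}$ with $\int_{B_R}|\na u|^n+|f|^{n'}\le\Lambda$. Then for almost every $r<R$,
\[
 \int_{\p B_r}T(\nu,\nu)=\frac1r\int_{B_r}|x-x_0|\,\big(W_x\cdot\nu+f\cdot\p_\nu u\big)\dd x .
\]
In particular, the left hand side is at most $C\Lambda$ in absolute value.
\end{prop}

\begin{proof}
Let $X=\zeta(|x-x_0|)(x-x_0)$, where $\zeta$ is smooth, constant near $0$ and zero near $R$. Cutting $X$ off in $B_\delta$ keeps its gradient bounded uniformly in $\delta$. Hence \eqref{conservation} holds for $X$ by dominated convergence. As $T$ is traceless, its left hand side equals $\int|x-x_0|\,\zeta'\,T(\nu,\nu)$. Now let $\zeta$ approach the characteristic function of $[0,r]$.
\end{proof}

For the Dirichlet energy this identity equates the radial and angular energies, and the latter can be estimated by Fourier series. Here $T(\nu,\nu)$ contains mixed terms, and the equation stays nonlinear however small the solution is. We will instead compare a solution with its own dilates.

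\begin{prop}\label{Liouville}
\textnormal{\textbf{(Liouville theorem.)}}
Fix $x_*\in\overline\Omega$ and $p_*\in N$, and write $W(P)$, $a(P)$ for $W(x_*,p_*,P)$, $a(x_*,p_*,P)$. Let $v\in W^{1,n}_{loc}(\R^n\setminus\{0\},\R^K)$ satisfy, with center $0$,
\[
 \diverg a(\na v)=0,\qquad \sup_{t>0}\int_{A_t}|\na v|^n<\infty,\qquad
 \int_{A_1}W(\na v)-\big(a(\na v)\nu\big)\cdot\p_\nu v=0 .
\]
Then $v$ is constant.
\end{prop}

\begin{proof}
Let $\chi_t$ be equal to $1$ on $B_t$, to $\log_2(2t/|x|)$ on $A_t$, and to $0$ elsewhere. Since $\chi_t-\chi_s$ has compact support in $\R^n\setminus\{0\}$, the flux
\[
 \Phi=\int a(\na v)\na\chi_t\dd x\in\R^K
\]
is independent of $t$. For $\lambda>0$ the dilate $v_\lambda(x)=v(\lambda x)$ solves the same equation. Because $a$ is homogeneous of degree $n-1$, a change of variables shows that it also has the same flux. Put
\[
 z=v_\lambda-v,\qquad Z=a(\na v_\lambda)-a(\na v).
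\]
Then $\diverg Z=0$, $Z\cdot\na z\ge0$, and $\int Z\na\chi_t=0$ for all $t$. We test with $(\chi_t-\chi_s)z$, where $2s<t$. In each of the two cutoff terms we may subtract from $z$ its mean over the corresponding annulus:
\[
 \int(\chi_t-\chi_s)\,Z\cdot\na z=-\int_{A_t}(Z\na\chi_t)\cdot(z-z_{A_t})+\int_{A_s}(Z\na\chi_s)\cdot(z-z_{A_s}).
\]
The norms $\|Z\|_{L^{n'}(A_t)}$ are bounded uniformly in $t$. So the Poincar\'e inequality gives
\begin{equation}\label{dilates}
 \int_{B_t\setminus B_{2s}}Z\cdot\na z\le C\|\na z\|_{L^n(A_t)}+C\|\na z\|_{L^n(A_s)} .
\end{equation}
The right hand side is bounded, hence $Z\cdot\na z$ is integrable on $\R^n$. By \eqref{monotone} it follows that $\|\na z\|_{L^n(A_t)}\to0$ as $t\to0$ and as $t\to\infty$. Using \eqref{dilates} once more we find $Z\cdot\na z=0$, and so $\na z=0$ by strict convexity.

Thus $v(\lambda x)-v(x)$ depends only on $\lambda$. It is a continuous homomorphism from $(0,\infty)$ to $\R^K$, so it equals $\xi\log\lambda$ for some $\xi\in\R^K$. Therefore
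\[
 v=\xi\log|x|+\psi,\qquad\psi\text{ homogeneous of degree }0 .
\]
Test the equation with $(\chi_2-\chi_1)\psi$. The two cutoff terms cancel by dilation invariance. Since $a(\na v)\cdot\na\psi$ is homogeneous of degree $-n$, we obtain $\int_{A_1}a(\na v)\cdot\na\psi=0$. Euler's identity and the last hypothesis now give
\[
 n\int_{A_1}W(\na v)=\int_{A_1}a(\na v)\cdot\na(\xi\log|x|)
 =\int_{A_1}\big(a(\na v)\nu\big)\cdot\p_\nu v=\int_{A_1}W(\na v).
\]
As $n\ge2$, the gradient of $v$ vanishes on $A_1$, and by homogeneity everywhere.
\end{proof}

\section{Neck estimates and removable singularities}

In this section we turn the Liouville theorem into a decay estimate. Compactness arguments of this kind are familiar from three-annulus lemmas, compare \cite{Simon,QT}. There the rate of decay comes from the spectrum of a linear operator. No spectrum is available here, so we let the exponent tend to zero along the contradicting sequence. The limit then has bounded energy on dyadic annuli, as Proposition \ref{Liouville} requires.

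\begin{prop}\label{decay}
\textnormal{\textbf{(Decay along necks.)}}
For every $\Lambda$ there are $\vep_1,\kappa\in(0,1)$ and $C$ with the following property. Let $u$ be as in Proposition \ref{Pohozaev}, let $0<\rho<R/2$, and put $e(t)=\int_{A_t}|\na u|^n$. If
\[
 \vep:=R+\sup_{\rho\le t\le R/2}e(t)\le\vep_1,
\]
then $e(t)\le C\vep\big((\rho/t)^\kappa+(t/R)^\kappa\big)$ for $\rho\le t\le R/2$.
\end{prop}

\begin{proof}
Suppose that for every $k\ge2$ the assertion fails with $\vep_1=\kappa=1/k$ and $C=k$. Denote the corresponding data by $u_k,f_k,x_k,\rho_k,R_k,e_k$ and $\vep^{(k)}\le1/k$. Let
\[
 q_k(t)=(\rho_k/t)^{1/k}+(t/R_k)^{1/k},
\]
and let $r_k$ maximize $e_k/q_k$ on $[\rho_k,R_k/2]$. With $\sigma_k^n=e_k(r_k)$ we have
\[
 k\,\vep^{(k)}q_k(r_k)<\sigma_k^n\le\vep^{(k)} .
\]
Hence $\sigma_k\to0$ and $q_k(r_k)<1/k$, so that $\rho_k/r_k\to0$ and $r_k/R_k\to0$. Since $\vep^{(k)}\ge R_k$ and $q_k(r_k)\ge r_k/R_k$, we also get
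\begin{equation}\label{negligible}
 r_k\le\sigma_k^n/k .
\end{equation}

Fix a unit vector $y_0$ and set
\[
 \tilde u_k(y)=u_k(x_k+r_ky),\qquad v_k=\sigma_k^{-1}\big(\tilde u_k-\tilde u_k(y_0)\big).
\]
We may assume that $x_k\to x_*$ and $\tilde u_k(y_0)\to p_*$. By the choice of $r_k$, for each $t>0$ and all large $k$,
\begin{equation}\label{growth}
 \int_{A_1}|\na v_k|^n=1,\qquad
 \int_{A_t}|\na v_k|^n\le\frac{q_k(tr_k)}{q_k(r_k)}\le\max\{t,t^{-1}\}^{1/k}.
\end{equation}
By \eqref{scaling}, \eqref{negligible} and \eqref{growth}, Theorem \ref{small} applies to $\tilde u_k$ on each fixed ball $B_{|y|/4}(y)$, with $\mathcal E\le C\sigma_k^n$. Hence the $v_k$ are locally uniformly H\"older continuous on $\R^n\setminus\{0\}$. As $v_k(y_0)=0$, a subsequence converges locally uniformly to some $v$.

Dividing \eqref{EL} by $\sigma_k^{n-1}$ gives
\[
 \big|\diverg a(x_k+r_ky,\tilde u_k,\na v_k)\big|\le C\sigma_k|\na v_k|^n+\sigma_k^{1-n}|\tilde f_k| .
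\]
The right hand side tends to zero in $L^1_{loc}$, again by \eqref{scaling} and \eqref{negligible}. By Lemma \ref{strong}, $v_k\to v$ strongly in $W^{1,n}_{loc}$, and $\diverg a(x_*,p_*,\na v)=0$.

Finally, let $T_k$ be the energy-momentum tensor of $u_k$. Proposition \ref{Pohozaev} and \eqref{negligible} yield
\[
 \sigma_k^{-n}\left|\int_{B_{2r_k}(x_k)\setminus B_{r_k}(x_k)}T_k(\nu,\nu)\dd x\right|\le C\Lambda\,\sigma_k^{-n}r_k\to0 .
\]
Together with \eqref{growth}, this shows that $v$ satisfies all hypotheses of Proposition \ref{Liouville}. So $v$ is constant, contradicting $\int_{A_1}|\na v|^n=1$.
\end{proof}

From now on we decrease $\vep_1$ so that $(1+\Lambda)\vep_1\le\vep_0$.

\begin{cor}\label{neck}
Under the assumptions of Proposition \ref{decay}, for $4\rho\le s<t\le R/4$,
\[
 \int_{B_t\setminus B_s}|\na u|^n+\Big(\osc_{B_t\setminus B_s}u\Big)^n\le C\big((\rho/s)^\kappa+(t/R)^\kappa\big).
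\]
\end{cor}

\begin{proof}
Let $\tau=|x-x_0|\in[s,t]$. The ball $B_{\tau/4}(x)$ lies in $A_{3\tau/4}$, and $\tau^{n'}\le\min\{\vep_1,(\tau/R)^\kappa\}$. So Theorem \ref{small} applies on this ball with $\mathcal E\le C((\rho/\tau)^\kappa+(\tau/R)^\kappa)$. This bounds both the energy and the $n$-th power of the oscillation on each dyadic piece of $B_t\setminus B_s$. It remains to sum geometric series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{removable}]
For small $R$ the hypothesis of Proposition \ref{decay} holds for every $\rho$. Letting $\rho\to0$ and then $s\to0$ in Corollary \ref{neck}, we see that $u$ has a limit at $x_0$. By Lemma \ref{cutoff} in the Appendix, \eqref{EL} holds across $x_0$. Theorem \ref{small} gives the H\"older continuity.
\end{proof}

\section{Energy identity}

In this section we prove Theorem \ref{main}. As in \cite{Parker}, each scale is chosen so that a fixed small amount of energy is left outside it.

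By a \emph{rescaling} we mean a sequence $U_k(y)=u_k(x_k+r_ky)$ of one of two kinds. Either $U_k=u_k$, with limit domain $D=\Omega$, or $x_k$ converges in $\Omega$ and $1\ge r_k\to0$, with limit domain $D=\R^n$. We pass to subsequences without further mention. Then $|\na U_k|^n\dd y$ converges to a measure $\mu$ on $D$, and the set
\[
 S=\{y\in D:\mu(\{y\})\ge\vep_0/2\}
\]
is finite. By Theorem \ref{small} and Lemma \ref{strong}, $U_k$ converges to its weak limit $U$ locally uniformly and strongly in $W^{1,n}_{loc}$ on $D\setminus S$. In particular, $\mu-|\na U|^n\dd y$ is supported on $S$.

We say that the rescaling \emph{decomposes} at $y\in S$ if $U$ extends continuously to $y$, and there are finitely many bubbles $\omega^i$ at $x_*=\lim(x_k+r_ky)$ and terms
\[
 \beta_k^i=\omega^i\big((\cdot-y_k^i)/\rho_k^i\big)-\omega^i(\infty),\qquad y_k^i\to y,\quad\rho_k^i\to0,
\]
with the following two properties:
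\begin{itemize}
\item $U_k-U-\sum_i\beta_k^i\to0$ in $L^\infty$ and in $W^{1,n}$ on a ball about $y$;
\item the limit of the measures $W(x_k+r_k\,\cdot,U_k,\na U_k)\dd y$ gives mass $\sum_iE_{x_*}(\omega^i)$ to $\{y\}$.
\end{itemize}
Outside any neighborhood of $y$, the $\beta_k^i$ tend to zero uniformly and their gradients tend to zero in $L^n$. Hence decompositions at all points of $S$ add up to a decomposition on every compact subset of $D$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\vep_*=\vep_1/4\le\vep_0/4$. We show by induction on $j$ that every rescaling decomposes at every point of $S$ of mass $m\le j\vep_*$. For $j=1$ there are no such points. For the inductive step we take the point to be the origin. Note that $m\ge2\vep_*$.

Choose $\delta\le\vep_1/2$ such that $\overline{B_{4\delta}(0)}$ lies in $D$, contains no other point of $S$, and satisfies $\int_{B_{4\delta}(0)}|\na U|^n<\vep_*$. For large $k$ we then have
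\begin{equation}\label{total}
 \int_{B_{2\delta}(0)}|\na U_k|^n<m+\vep_*,
\end{equation}
and we can choose $\rho_k<\delta$ and $|y_k|\le\delta$ such that
\begin{equation}\label{choice}
 \int_{B_{\rho_k}(y_k)}|\na U_k|^n=\max_{|y|\le\delta}\int_{B_{\rho_k}(y)}|\na U_k|^n=m-\vep_* .
\end{equation}
Since the origin has mass $m$ and is the only atom nearby, $\rho_k\to0$ and $y_k\to0$.

The sequence $V_k(z)=U_k(y_k+\rho_kz)$ is again a rescaling. Denote its limit by $\omega$. By \eqref{choice}, all its concentration points have mass at most $m-\vep_*$, so it decomposes at each of them by the induction hypothesis. In particular $\omega$ is continuous on $\R^n$. By Lemma \ref{limit} in the Appendix, it is stationary for $E_{x_*}$ with zero error. Let $\beta_k^i$, $i\ge1$, be the terms of these decompositions, written in the variable $y$.

We now consider the neck. By \eqref{total} and \eqref{choice}, the integral of $|\na U_k|^n$ over $B_\delta(y_k)\setminus B_{\rho_k}(y_k)$ is at most $2\vep_*$. So Corollary \ref{neck} applies to $u_k$ with center $x_k+r_ky_k$ and radii $\rho=r_k\rho_k$ and $R=r_k\delta$. For $L\ge4$ and large $k$ it gives
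\begin{equation}\label{noneck}
 \int_{\Gamma_{k,L}}|\na U_k|^n+\Big(\osc_{\Gamma_{k,L}}U_k\Big)^n\le CL^{-\kappa},
 \qquad\Gamma_{k,L}=B_{\delta/L}(y_k)\setminus B_{L\rho_k}(y_k).
\end{equation}
Take $L$ so large that $B_L(0)$ contains the concentration points of $V_k$, and let $k\to\infty$. We find that the values of $U$ on $\{0<|y|<\delta/L\}$, together with those of $\omega$ on $\{|z|>L\}$, form a set of diameter at most $CL^{-\kappa/n}$. Thus the limits $U(0)$ and $\omega(\infty)$ exist and agree. Moreover,
\begin{equation}\label{close}
 \limsup_{k\to\infty}\,\sup_{\Gamma_{k,L}}|U_k-U(0)|\le CL^{-\kappa/n}.
\end{equation}
So $\omega$ is a bubble or a constant. Put
\[
 \beta_k^0=\omega\big((\cdot-y_k)/\rho_k\big)-\omega(\infty),\qquad \mathcal R_k=U_k-U-\sum_{i\ge0}\beta_k^i .
\]
We estimate $\|\mathcal R_k\|_{L^\infty}+\|\na\mathcal R_k\|_{L^n}$ on three regions.
\begin{itemize}
\item On $B_{L\rho_k}(y_k)$ it tends to zero for fixed $L$. This follows from the decomposition of $V_k$, the continuity of $U$, the integrability of $|\na U|^n$, and the equality $U(0)=\omega(\infty)$.
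\item On $B_\delta(0)\setminus B_{\delta/L}(y_k)$ it tends to zero for fixed $L$, since this holds for $U_k-U$ and for each $\beta_k^i$.
\item On $\Gamma_{k,L}$ it tends to zero when first $k\to\infty$ and then $L\to\infty$. Indeed, this holds for $U_k-U(0)$ by \eqref{noneck} and \eqref{close}. It holds for $U-U(0)$ and for each $\beta_k^i$ because $U$, $\omega$ and the $\omega^i$ have finite energy and have limits at the relevant ends.
\end{itemize}
Hence $\mathcal R_k\to0$ in $L^\infty$ and in $W^{1,n}$ on $B_\delta(0)$.

By \eqref{noneck} the neck carries no energy in the limit. So the mass of the limiting energy measure at the origin is the limit, as $k\to\infty$ and then $L\to\infty$, of the energy of $V_k$ on $B_L(0)$. By the induction hypothesis this equals $E_{x_*}(\omega)+\sum_{i\ge1}E_{x_*}(\omega^i)$. The induction is complete.

All masses are at most $\Lambda$, so the sequence $u_k$ itself decomposes at each of its concentration points. This gives the continuity of $u$, \eqref{decomposition} and \eqref{identity}. Equation \eqref{EL} passes to the limit away from $S$, and it extends across $S$ by Lemma \ref{cutoff}.
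\end{proof}

\section{Failure of quantization above the critical dimension}

In this section we prove Theorem \ref{failure}. We construct a solution which is localized about the $x_3$-axis and rotates in the target as $x_3$ varies. For such maps the anisotropic term is of first order in the transverse derivatives. It fixes a length scale, much as the chiral term does for magnetic skyrmions \cite{Melcher}.

Write $d=\p_1v^1+\p_2v^2$, $Jw=(-w^2,w^1,0)$ and $j=Jw\cdot\p_3w$. Since $|dj|\le\sqrt2\,|\na v||\na w|$,
\begin{equation}\label{near}
 \big|W_\vep-\tfrac12|\na u|^2\big|\le\vep|\na u|^2 .
\end{equation}
The Euler--Lagrange equations are
\begin{equation}\label{EL3}
 \Pi_v\big(-\Delta v+\vep(\p_1j,\p_2j,0)\big)=0,\qquad
 \Pi_w\big(-\Delta w+2\vep d\,J\p_3w+\vep\,\p_3d\,Jw\big)=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{failure}]
For maps independent of $x_3$ we have $W_\vep=\frac12|\na u|^2$, and \eqref{EL3} says that $v$ and $w$ are harmonic maps $\R^2\to\sph^2$. If their energy is finite they extend to harmonic maps $\sph^2\to\sph^2$ \cite{SU}. These are holomorphic or antiholomorphic, with energy $4\pi|\deg|$. This proves the last assertion.

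\emph{Step 1. The reduced energy.} With $x_1+ix_2=e^{s+i\theta}$, consider
\begin{equation}\label{ansatz}
 v=\big(e^{i\theta}\sin h(s),\cos h(s)\big),\qquad w=\big(e^{i(2\theta+x_3)}\sin g(s),\cos g(s)\big).
\end{equation}
Both energy densities are independent of $x_3$. The integrals of $\frac12|\na u|^2$ and of $W_\vep$ over a horizontal plane are $2\pi H$ and $2\pi I$, where $I=H-\vep P$ and
\begin{gather*}
 H=\frac12\int_\R h'^2+\sin^2h+g'^2+4\sin^2g\dd s+\frac M2,\\
 M=\int_\R e^{2s}\sin^2g\dd s,\qquad P=\int_\R e^s(h'\cos h+\sin h)\sin^2g\dd s .
\end{gather*}
By \eqref{near}, $I\ge\frac9{10}H$. If $H<\infty$, then $\cos h$ and $\cos g$ have finite total variation and $\sin h,\sin g\in L^2$. Thus $h$ and $g$ have limits in $\pi\Z$ at $\pm\infty$, and
\[
 \tau=\int_\R h'\sin h+2g'\sin g\dd s\in2\Z,\qquad \tau\le H-M/2 .
\]
Completing squares, we get
\begin{equation}\label{G}
 G:=I-\tau=\frac12\int_\R(h'-\sin h)^2+(g'-2\sin g)^2\dd s+\frac M2-\vep P .
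\end{equation}

\emph{Step 2. Minimization.} We minimize $G$ among all $h,g\in W^{1,2}_{loc}(\R)$ with $H\le7$. For
\[
 h=2\arctan e^{s+t},\qquad g=2\arctan e^{2(s+t)},
\]
the squares in \eqref{G} vanish and $H=6+M/2$. Moreover $M=c_1e^{-2t}$ and $P=c_2e^{-t}$ with $0<c_1,c_2<\infty$. Taking $t$ large shows that $\inf G<0$.

Take a minimizing sequence, normalized by $h(0),g(0)\in[0,2\pi]$. A subsequence converges locally uniformly and weakly in $W^{1,2}_{loc}$. The quantities $H$ and $G+\vep P$ are lower semicontinuous, and the part of $P$ over any interval $[-L,L]$ converges. The part of $P$ over $s<-L$ is $O(e^{-L})$. For $s>L$,
\[
 \sin^2g(s)\le2\int_L^\infty|g'||\sin g|\le Ce^{-L}M^{1/2},
\]
so by the Cauchy--Schwarz inequality the part of $P$ over $s>L$ is $O(e^{-L/2})$. Hence $P$ converges, and a minimizer $(h,g)$ exists.

Since $G<0$, we have $P\ne0$ and thus $M>0$. Therefore
\[
 \tfrac9{10}H\le I<\tau<H\le7 .
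\]
It follows that $\tau\in\{2,4,6\}$, that $H<\frac{10}9\tau<7$, and that
\begin{equation}\label{between}
 \tau-1<I<\tau<H<\tau+1 .
\end{equation}

\emph{Step 3. The equations.} The constraint $H\le7$ is not active, and compactly supported variations do not change $\tau$. So $h$ and $g$ are smooth solutions of
\begin{align*}
 -h''+\sin h\cos h+\vep e^s(\sin^2g)'\cos h&=0,\\
 -g''+\big(4+e^{2s}-2\vep e^s(h'\cos h+\sin h)\big)\sin g\cos g&=0 .
\end{align*}
For the map \eqref{ansatz} we have $d=e^{-s}(h'\cos h+\sin h)$, $j=\sin^2g$ and $\p_3w=Jw$. The azimuthal components of \eqref{EL3} vanish identically, and the meridional components are $e^{-2s}$ times the two equations above. Thus $u=(v,w)$ solves \eqref{EL3} off the axis. On the punctured plane $x_3=0$, with the derivatives taken in that plane, this means
\[
 -\Delta v=|\na v|^2v-\vep\,\Pi_v(\na|Jw|^2,0),\qquad
 -\Delta w=|\na w|^2w-(1-2\vep d)\,\Pi_w(w^1,w^2,0).
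\]
By Lemma \ref{cutoff} these equations hold weakly across the origin. The last term of each is in $L^2_{loc}$, and $|\na v|^2v^i=\sum_l(v^i\na v^l-v^l\na v^i)\cdot\na v^l$, and likewise for $w$.

We use the following result of Sharp and Topping \cite[Theorem 1.1]{ST}. If $u\in W^{1,2}$ solves $-\Delta u=\mathcal A\cdot\na u+F$ on a disk, with $\mathcal A\in L^2$ antisymmetric and $F\in L^p$, $1<p<2$, then $u\in W^{2,p}_{loc}$. It gives $\na v,\na w\in L^q_{loc}$ for all $q<\infty$, and then $L^q$ and Schauder estimates give smoothness at the origin. By \eqref{ansatz}, $u$ is a smooth solution on all of $\R^3$.

\emph{Step 4. Concentration.} The maps $u_k(x)=u(kx)$ are smooth critical points. They converge to a constant away from $\ell$, because $h$ and $g$ have limits in $\pi\Z$ at $+\infty$. Their energy densities have the form $k^2e(kx_1,kx_2)$ with $e\in L^1(\R^2)$. Hence the measures converge as asserted, with $\Theta=2\pi I$ and $\Theta'=2\pi H$. By \eqref{between} neither number lies in $4\pi\Z$.
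\end{proof}

\begin{remark}
Since $u$ is uniformly continuous and tends to a constant away from $\ell$, every nonconstant blow-up limit of $(u_k)$ is a translate of a dilate of $u$. None of these is invariant along a line. So no two-dimensional bubble can be extracted from this sequence at all. Adding variables on which the maps do not depend gives examples in every dimension $m\ge3$.
\end{remark}

\section{Appendix}

Here we extend the two variational equations across isolated points. For the first we use the logarithmic cutoff argument, as in the appendices of \cite{Jost} and \cite{JWZ}.

\begin{lemma}\label{cutoff}
Let $B\subset\R^n$ be a ball about the origin, $A\in L^{n'}(B)$ and $F\in L^1(B)$. If $-\diverg A=F$ in $B\setminus\{0\}$, then the same holds in $B$.
\end{lemma}

\begin{proof}
Let $\zeta_m$ vanish for $|x|\le m^{-2}$, equal $1$ for $|x|\ge m^{-1}$, and be affine in $\log|x|$ in between. Then $\int|\na\zeta_m|^n=C(\log m)^{1-n}\to0$. Test with $\zeta_m\varphi$, where $\varphi\in C_c^\infty(B)$, and let $m\to\infty$.
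\end{proof}

This argument does not apply to the energy-momentum tensor, which is only in $L^1$. For that tensor we use the approximating sequence.

\begin{lemma}\label{limit}
Let $V_k(z)=u_k(x_k+r_kz)$ be a rescaling with $x_k\to x_*$ and $r_k\to0$. Then its limit $\omega$ satisfies \eqref{outer} and \eqref{inner} on $\R^n$, for the energy $E_{x_*}$ and with $f=0$.
\end{lemma}

\begin{proof}
The convergence is strong outside a finite set $\{z_l\}$, and the errors tend to zero by \eqref{scaling}. So \eqref{EL} holds for $\omega$ outside this set, and by Lemma \ref{cutoff} everywhere.

Along a subsequence, the energy-momentum tensors of $V_k$ converge as measures to $T\dd z+\sum_lM^l\delta_{z_l}$, where $T$ is the tensor of $\omega$ and the $M^l$ are matrices. The right hand side of \eqref{conservation} for $V_k$ is $O(r_k)$. Hence
\[
 \int T_{\alpha\beta}\,\p_\beta X^\alpha\dd z+\sum_lM^l_{\alpha\beta}\,\p_\beta X^\alpha(z_l)=0
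\]
for all $X\in C_c^\infty(\R^n,\R^n)$. Take $X(z)=\delta\,Y((z-z_l)/\delta)$ with $Y\in C_c^\infty$, and let $\delta\to0$. The integral tends to zero because $T\in L^1$. Since $\na Y(0)$ is arbitrary, $M^l=0$ for each $l$. This proves \eqref{inner}.
\end{proof}

\end{document}
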